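\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=2.5cm]{geometry}

\def\P{\mathbb P}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\C{\mathcal C}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\dd{{\,\mathrm{d}}}
\def\ee{{\mathrm{e}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\Large Existence and uniqueness of strong solutions of monotone gradient equations driven by white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A log-concave probability measure $\mu$ on a space of sequences, functions or distributions formally defines the monotone equation $\dd X=\nabla\log\mu(X)\dd t+\sqrt2\dd W$, driven by white noise. We prove that this equation always has a pathwise unique strong solution. No density, differentiability or Gaussian reference measure is required. Solutions driven by the same noise depend H\"older continuously on $\mu$, with universal constants. For measures on the Hilbert space of the noise, a one-sided Lipschitz drift with memory may be added. As applications we obtain strong solutions of the dynamical sinh-Gordon and Liouville equations up to and including the critical coupling, and of the gap equations of Dyson's infinite particle system for every $\beta>0$. An appendix contains the finite-dimensional estimates, among them an approximate integration by parts formula for two different log-concave measures.
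\end{abstract}

\section{Introduction}

In finite dimensions a one-sided Lipschitz, or monotonicity, condition suffices for the existence of a unique strong solution of a stochastic equation. We refer to Krylov \cite{Kr90} for continuous coefficients, to C\'epa \cite{Ce98} and also \cite{GPS26} for multivalued drifts, and to von Renesse and Scheutzow \cite{RS10} for equations with memory. As is stressed in \cite{RS10}, the principle matters most in infinite dimensions, where monotonicity is often the only good property of the drift. The general theories available there \cite{PR07,Ra96,GT14,GT16} require the noise to take values in the Hilbert space in which the drift is monotone. This excludes space-time white noise.

With white noise the drift is typically not a vector in that space along the solution, and it may exist only after renormalization. Strong solutions have been obtained under additional hypotheses: a square integrable nonlinearity \cite{DR02,DRW09}, particular obstacle problems \cite{NP92,DZ07}, reflection at a smooth convex set \cite{BDT09,RZZ12}, a small coupling constant or a sign condition \cite{Ga20,ORW21,HKK23}. For gradient systems there is a general theory \emph{in law}, due to Ambrosio, Savar\'e and Zambotti \cite{ASZ09}; see also \cite{AES16}. It starts from the invariant measure, whose log-concavity expresses the monotonicity of the drift. It attaches a Markov process to every log-concave measure on a Hilbert space and shows that the law of the process depends continuously on the measure. It does not decide whether the process is a function of the noise.

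We prove that it always is. The measure may be any log-concave measure on $\R^\N$, so distribution-valued fields and infinite particle systems are included. We also prove that two equilibrium solutions $X,Y$ with the same noise and \emph{different} log-concave laws satisfy
\[
\E|F(X(t))-F(Y(t))|^2\le C(1+t)\bigl(\E[1\wedge|X(0)-Y(0)|^2]\bigr)^{1/9}
\]
for observables $F$ bounded by $1$ and with Lipschitz constant $1$. Here $C$ is universal. The drifts do not appear on the right, and the two laws may be mutually singular. Thus the convergence in probability of a regularized equation follows from a static statement about its invariant measure. To our knowledge the estimate is new in finite dimensions as well.

The usual proof applies It\^o's formula and Gronwall's lemma to the distance between two approximations. It is not available here, because the difference of their drifts is not small. For existence we use instead the chaos expansion of Veretennikov and Krylov \cite{VK76}, which Le Jan and Raimond \cite{LR02} extended to Dirichlet forms. In general the sum of that expansion is a random Markov kernel. Monotonicity gives a dimension-free bound on its tail, and this forces the kernel to be a point mass. The use of Malliavin bounds for compactness goes back to \cite{DMN92}. For stability we slightly decorrelate the two noises and use an approximate integration by parts formula, proved in the appendix. Its proof combines the Lasry--Lions regularization \cite{LL86} with the Bakry--\'Emery gradient bounds, which are a familiar tool in the qualitative stability theory of metric measure spaces \cite{AH17}.

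Throughout, the noise is additive and the singular part of the drift is a gradient. State-dependent noise, which is allowed in \cite{RS10}, is not treated.

\section{Set Up and Main Results}

Let $E=\R^\N$ carry the product topology. Let $H=\ell^2$, with inner product $\langle\cdot,\cdot\rangle$, norm $|\cdot|$ and standard basis $(e_i)$, and put $|x|=\infty$ for $x\notin H$. The projection onto the first $N$ coordinates is $\pi_N$. Spaces of functions or distributions are brought into this form by expanding in an orthonormal basis of test functions. On a filtered probability space $(\Omega,\F,(\F_t),\P)$ satisfying the usual conditions, let $W=(W_i)$ be a sequence of independent $(\F_t)$-Brownian motions.

A probability measure $\mu$ on $E$ is \emph{log-concave} if each of its finite-dimensional marginals has a log-concave density on some affine subspace. The coordinates then have moments of all orders. The class is preserved by weak limits, continuous linear maps, convolutions, and reweighting by $\ee^{-U}$ with a convex Borel function $U\ge0$; see \cite{Bo74}. We study
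\begin{equation}\label{eq}
\dd X(t)=\nabla\log\mu(X(t))\dd t+\sqrt2\dd W(t).
\end{equation}

The drift need not exist as a function, so we interpret \eqref{eq} through It\^o's formula. Let $\cS$ be the space of $C_b^\infty$ functions of finitely many coordinates, and let $\G$ be the closure of $\{(u,\nabla u):u\in\cS\}$ in $L^2(\mu)\times L^2(\mu;H)$. If $(u,\theta)\in\G$ for some $\theta$, let $Du$ be the $\theta$ of least norm. Then $D$ is a closed, densely defined linear operator. It is the closure of $\nabla$ whenever $\nabla$ is closable. Put
\[
L=-D^*D,\qquad P_t=\ee^{tL},
\]
and write $\|\cdot\|_\mu$ for the norms of $L^2(\mu)$ and $L^2(\mu;H)$.

\begin{definition}\label{def}
A continuous adapted $E$-valued process $X$ is a \emph{solution} of \eqref{eq} on a time interval $I$ if the law of $X(t)$ is absolutely continuous with respect to $\mu$ for all $t\in I$, and if for all $u\in\dom L$ and $s<t$ in $I$, almost surely, the integrals below exist and
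\begin{equation}\label{ito}
u(X(t))-u(X(s))=\int_s^tLu(X(v))\dd v+\sqrt2\int_s^t\langle Du(X(v)),\dd W(v)\rangle .
\end{equation}
Unless stated otherwise, $I=[0,\infty)$. The solution is \emph{strong} if it is adapted to the completed filtration of $X(0)$ and $W$. It is an \emph{equilibrium solution} if $X(t)$ has law $\mu$ for all $t$.
\end{definition}

This is the notion of solution furnished by the theory of Dirichlet forms \cite{AR91}. Reflection and boundary conditions are encoded in $\dom L$. All uniqueness statements for \eqref{eq} refer to this definition.

We approximate \eqref{eq} by classical equations. Let $\mu_N=\ee^{-V_N}\dd x$ be the convolution of $\mu\circ\pi_N^{-1}$ with the centred Gaussian law of covariance $N^{-2}\mathrm{Id}$ on $\R^N$. By Lemma \ref{smooth}, $\nabla V_N$ is monotone and Lipschitz. Consider
\begin{equation}\label{scheme}
\dd Y^N=-\nabla V_N(Y^N)\dd t+\sqrt2\dd(\pi_NW).
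\end{equation}

\begin{theorem}\label{main}
Let $\mu$ be a log-concave probability measure on $E$. Let $\xi$ be $\F_0$-measurable, with a law that is absolutely continuous with respect to $\mu$.
\begin{itemize}
\item[(i)] Equation \eqref{eq} has a strong solution $X$ with $X(0)=\xi$, and every solution starting from $\xi$ is indistinguishable from $X$. If $\xi$ has law $\mu$, then $X$ is an equilibrium solution.
\item[(ii)] The solutions of \eqref{scheme} with $Y^N(0)=\pi_N\xi$ converge to $X$ in probability in $C([0,T];E)$ for all $T$.
\item[(iii)] If $B_i\in L^1(\mu)$ satisfies $\int\partial_iu\dd\mu=-\int uB_i\dd\mu$ for all $u\in\cS$, then
\[
X_i(t)=\xi_i+\int_0^tB_i(X(s))\dd s+\sqrt2\,W_i(t).
\]
\end{itemize}
\end{theorem}

\begin{theorem}\label{stab}
There is a universal constant $C$ with the following property. Let $X,Y$ be equilibrium solutions for two log-concave measures $\mu,\nu$ on $E$, driven by the same $W$. If $F$ depends on finitely many coordinates, is $1$-Lipschitz and satisfies $|F|\le1$, then for all $t\ge0$
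\begin{equation}\label{stabineq}
\E|F(X(t))-F(Y(t))|^2\le C(1+t)\bigl(\E[1\wedge|X(0)-Y(0)|^2]\bigr)^{1/9}.
\end{equation}
\end{theorem}

For a suitable coupling of the initial values, the right side is small if $\mu$ and $\nu$ are close in total variation, or if they live on $H$ and are close in the Prokhorov metric. We do not claim that the exponent is optimal. Log-concavity cannot be dropped. The measures proportional to $\ee^{-x^2/2-\sin nx}\dd x$ converge weakly to the standard Gaussian law, but their diffusions homogenize to one with a smaller diffusion constant.

If $\mu$ lives on $H$, one can start from every point of its support and add an arbitrary forcing term $b$.

\begin{theorem}\label{flow}
Let $\mu$ be log-concave with $\mu(H)=1$, and let $S$ be its support in $H$. There is a random map $\Phi:S\times L^1_{\rm loc}([0,\infty);H)\to C([0,\infty);S)$ such that each $\Phi(x,b)$ starts at $x$ and is adapted to the completed filtration of $W$, and such that the following holds.
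\begin{itemize}
\item[(i)] Almost surely, for all $x,y,b,c$ and all $s\le t$, the difference $Z=\Phi(x,b)-\Phi(y,c)$ satisfies
\begin{equation}\label{mono}
|Z(t)|^2\le|Z(s)|^2+2\int_s^t\langle Z(v),b(v)-c(v)\rangle\dd v .
\end{equation}
\item[(ii)] For each $x\in S$, $\Phi(x,0)$ is the only solution on $(0,\infty)$ which tends to $x$ in $H$ as $t\downarrow0$. If $b$ is bounded and predictable, the same holds for $\Phi(x,b)$ when $\sqrt2\dd W$ is replaced by $\sqrt2\dd W+b\dd t$ in \eqref{ito}.
\item[(iii)] Let log-concave measures $\mu^n$ converge weakly to $\mu$ on $H$, and let $x^n\in\operatorname{supp}\mu^n$ converge to $x\in S$. Then $\Phi^n(x^n,b)\to\Phi(x,b)$ in probability in $C([0,T];H)$ for all $b$ and $T$.
\end{itemize}
\end{theorem}

For example, $\mu$ may be a Gaussian measure $\gamma$ on $H$ conditioned on any closed convex set $A$ of positive measure. Part (iii) then applies to the penalizations $\mu^n\propto\ee^{-n\operatorname{dist}(\cdot,A)^2}\gamma$.

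Next we add memory. Fix $r>0$, let $\C=C([-r,0];H)$ with the supremum norm $\|\cdot\|$, and denote segments by $X_t(u)=X(t+u)$. Let $f:\C\to H$ be continuous and bounded on bounded sets. We impose a global form of the condition of \cite{RS10}: for some $K\ge0$ and $r_0\in(0,r]$,
\begin{equation}\label{M}\tag{M}
\langle f(x)-f(y),x(0)-y(0)\rangle\le K\|x-y\|^2\quad\text{whenever $x=y$ on $[-r,-r_0]$.}
\end{equation}

\begin{theorem}\label{memory}
Let $\mu$ be as in Theorem \ref{flow} and let $f$ satisfy \eqref{M}. For every $\F_0$-measurable $\varphi\in\C$ with $\varphi(0)\in S$, the equation
\[
\dd X(t)=\bigl(\nabla\log\mu(X(t))+f(X_t)\bigr)\dd t+\sqrt2\dd W(t),\qquad X_0=\varphi,
\]
understood as $X=\Phi(\varphi(0),f(X_\cdot))$ on $[0,\infty)$, has exactly one continuous solution. It is adapted to the completed filtration of $\varphi$ and $W$.
\end{theorem}

We close with two applications in which $\mu(H)=0$. For the first, let $H=L^2(\T^2)$ with the real Fourier basis, and let $\gamma$ be the centred Gaussian measure with covariance $(1-\Delta)^{-1}$. Fix $0<\alpha\le\sqrt{8\pi}$, constants $a_\pm\ge0$, and a smooth, nonnegative, radial, compactly supported mollifier $\varrho_\eps$. Put
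\[
M^\eps_\pm(\phi)=c_\eps\exp\Bigl(\pm\alpha\,\varrho_\eps*\phi-\frac{\alpha^2}2\operatorname{Var}_\gamma(\varrho_\eps*\phi)\Bigr),
\]
where $c_\eps=1$ if $\alpha^2<8\pi$ and $c_\eps=\sqrt{\log(1/\eps)}$ if $\alpha^2=8\pi$. As measures on $\T^2$, the $M_\pm^\eps$ converge weakly in $\gamma$-probability to finite random measures $M_\pm$ that do not depend on the mollifier. See \cite{Be17} for $\alpha^2<8\pi$ and \cite{DRSV14,JSW19,Po21} for $\alpha^2=8\pi$. This is the only fact about multiplicative chaos that we use.

\begin{theorem}\label{sinh}
Let the law of the $\F_0$-measurable variable $\xi$ be absolutely continuous with respect to $\gamma$. As $\eps\to0$, the solutions of
\begin{equation}\label{sinheq}
\dd\phi=\bigl[(\Delta-1)\phi-\alpha\varrho_\eps*\bigl(a_+M^\eps_+(\phi)-a_-M^\eps_-(\phi)\bigr)\bigr]\dd t+\sqrt2\dd W,\qquad\phi(0)=\xi,
\end{equation}
converge in probability in $C([0,T];H^{-\delta}(\T^2))$ for all $\delta,T>0$. The limit is the strong solution of \eqref{eq} for $\mu\propto\exp(-a_+M_+(\T^2)-a_-M_-(\T^2))\gamma$. Tested against trigonometric polynomials, it satisfies
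\[
\dd\phi=\bigl[(\Delta-1)\phi-\alpha a_+M_+(\phi)+\alpha a_-M_-(\phi)\bigr]\dd t+\sqrt2\dd W .
\]
\end{theorem}

The Liouville case $a_-=0$ with $\alpha^2<8\pi$ is due to \cite{HKK23}. The sinh-Gordon case $a_+=a_-$ was treated for small $\alpha$ in \cite{Ga20,ORW21}. We know of no earlier construction of strong solutions at $\alpha^2=8\pi$ in either case.

For the second application fix $\beta>0$. Consider increasing sequences $(x_i)_{i\in\Z}$ with $x_{i+n}=x_i+n$, modulo translation, with density proportional to $\prod_{0\le i<j<n}\sin^\beta(\pi(x_j-x_i)/n)$. This is the circular $\beta$-ensemble. Let $\mu^n$ be the law of the gaps $y_i=x_{i+1}-x_i$ on $\R^\Z$. The gaps have mean one, so $(\mu^n)$ is tight. Let $\mu$ be a limit point. It describes the bulk limit of the ensemble (cf.\ \cite{KS09}) as seen from a particle.

\begin{theorem}\label{dyson}
Let $(W_i)_{i\in\Z}$ be independent Brownian motions. For every $\beta>0$ there is a continuous process $y$, with law $\mu$ at each time and adapted to the completed filtration of $y(0)$ and $W$, such that for all $i\in\Z$
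\begin{equation}\label{dysoneq}
\dd y_i=\beta\Bigl(\frac2{y_i}-\sum_{j\ne i,i+1}\frac{y_i}{(x_j-x_i)(x_j-x_{i+1})}\Bigr)\dd t+\sqrt2\dd(W_{i+1}-W_i).
\end{equation}
\end{theorem}

For $\beta\ge1$, strong existence and pathwise uniqueness for an explicit class of initial configurations were proved by Tsai \cite{Ts16}. Theorem \ref{dyson} includes the colliding regime $\beta<1$.

\section{Proof of Theorem \ref{main}}

We first rewrite the equation in a form that can be iterated. The spectral theorem gives
\begin{equation}\label{energy}
2\int_0^t\|DP_sg\|_\mu^2\dd s=\|g\|_\mu^2-\|P_tg\|_\mu^2,\qquad g\in L^2(\mu).
\end{equation}

\begin{lemma}\label{mild}
Let $X$ be continuous and adapted, and suppose that the law of $X(t)$ is at most $c\mu$ for all $t$. Then $X$ is a solution if and only if, for all $g\in L^2(\mu)$ and $t\ge0$,
\begin{equation}\label{mildeq}
g(X(t))=P_tg(X(0))+\sqrt2\int_0^t\langle DP_{t-s}g(X(s)),\dd W(s)\rangle .
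\end{equation}
\end{lemma}

\begin{proof}
The linear maps $h\mapsto h(X(s))$ from $L^2(\mu)$ to $L^2(\P)$ are uniformly bounded, and they are continuous in $s$ for $h\in\cS$. Hence they are jointly continuous in $(s,h)$. Let $X$ be a solution, $g\in\dom L$ and $u_s=P_{t-s}g$. For $s<s'\le t$,
\begin{multline*}
u_{s'}(X(s'))-u_s(X(s))=\int_s^{s'}\bigl(Lu_{s'}(X(v))-Lu_v(X(s))\bigr)\dd v\\
+\sqrt2\int_s^{s'}\langle Du_{s'}(X(v)),\dd W(v)\rangle .
\end{multline*}
Summing over a partition whose mesh tends to zero gives \eqref{mildeq}. By \eqref{energy} it extends to $g\in L^2(\mu)$.

Conversely, assume \eqref{mildeq} and let $u\in\dom L$. Take $g=Lu$ and integrate in time. The stochastic Fubini theorem gives
\[
\int_0^tLu(X(s))\dd s=(P_tu-u)(X(0))+\sqrt2\int_0^t\langle D(P_{t-s}u-u)(X(s)),\dd W(s)\rangle .
\]
Subtracting this from \eqref{mildeq} with $g=u$ yields \eqref{ito}.
\end{proof}

For an initial value $\xi$ with law at most $c\mu$, define
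\begin{equation}\label{chaos}
J^0_tg=P_tg(\xi),\qquad J^{k+1}_tg=\sqrt2\sum_i\int_0^tJ^k_s(D_iP_{t-s}g)\dd W_i(s).
\end{equation}
By \eqref{energy} and induction, $\E|J^k_tg|^2\le c\|g\|_\mu^2$. Let $X$ be a solution as in Lemma \ref{mild} with $X(0)=\xi$, and put $Q^m_tg=g(X(t))-\sum_{k<m}J^k_tg$. By \eqref{mildeq}, the remainders $Q^m$ satisfy the same recursion as the $J^k$. Therefore
\begin{equation}\label{rem}
\E|Q^m_tg|^2\le c\,q^m_t(g),
\end{equation}
where
\[
q^0_t(g)=\|g\|_\mu^2,\qquad q^{m+1}_t(g)=2\sum_i\int_0^tq^m_s(D_iP_{t-s}g)\dd s .
\]
For an equilibrium solution, \eqref{rem} is an equality with $c=1$. Moreover, $Q^m_tg$ is an $m$-fold iterated It\^o integral. It is thus orthogonal to all multiple Wiener integrals of order less than $m$ with $\F_0$-measurable kernels. Hence $J^k_tg$ is the $k$-th chaos component of $g(X(t))$, conditionally on $\F_0$.

Now let $\xi$ have law $\mu$. Enlarge $\F_0$ by a sequence $\zeta$ of independent standard normal variables, independent of everything else. Then $\xi^N=\pi_N(\xi+\zeta/N)$ has law $\mu_N$. Composition with $\xi$ and $\xi^N$ identifies $L^2(\mu)$ and $L^2(\mu_N)$ with closed subspaces of $\cL=L^2(\sigma(\xi,\zeta))$, and likewise for $H$-valued functions. Let $\G^N,D^N,L^N,P^N_t$ be the objects associated with $\mu_N$. We extend $P_t^N$ and $R^N=(1-L^N)^{-1}$ by zero on the orthogonal complement of $L^2(\mu_N)$ in $\cL$.

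\begin{lemma}\label{mosco}
Let $g\in L^2(\mu)$ and $t>0$. Then $P^N_tg\to P_tg$ in $\cL$, and
\[
\int_0^t\E|D^NP^N_sg-DP_sg|^2\dd s\to0 .
\]
\end{lemma}

\begin{proof}
Let $\Pi$ and $\Pi^N$ be the orthogonal projections of $\cL\times L^2(\sigma(\xi,\zeta);H)$ onto $\G$ and $\G^N$. For $u\in\cS$ we have $(u,\nabla u)(\xi^N)\to(u,\nabla u)(\xi)$. Hence $\Pi^Nz\to z$ for all $z\in\G$. Also, conditional expectation given $\xi$ maps $\G^N$ into $\G$, because Gaussian convolution commutes with the gradient.

Put $z=(g,0)$. Then $z-\Pi z$ is $\sigma(\xi)$-measurable and orthogonal to $\G$, so it is orthogonal to $\G^N$. Thus $\Pi^Nz=\Pi^N\Pi z\to\Pi z$. With $R=(1-L)^{-1}$, this reads
\begin{equation}\label{res}
(R^Ng,D^NR^Ng)\to(Rg,DRg).
\end{equation}
The operators $R^N$ and $R$ are self-adjoint with spectrum in $[0,1]$. Polynomial approximation therefore gives $\psi(R^N)g\to\psi(R)g$ for $\psi\in C[0,1]$. Take $\psi(v)=v^{-1}\ee^{s-s/v}$, with $\psi(0)=0$. Then for each $s>0$
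\[
(P^N_sg,D^NP^N_sg)=\Pi^N(\psi(R^N)g,0)\to\Pi(\psi(R)g,0)=(P_sg,DP_sg),
\]
by \eqref{res} applied to $\psi(R)g$. Finally, \eqref{energy} yields
\[
\limsup_N\int_0^t\E|D^NP^N_sg|^2\dd s\le\int_0^t\E|DP_sg|^2\dd s .
\]
Together with the convergence for each $s$, this proves the second claim.
\end{proof}

In particular $P_t$ preserves positivity and constants. Being symmetric, it extends to a strongly continuous contraction semigroup on $L^1(\mu)$.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence and convergence.} Let $\xi$ have law $\mu$, and let $X^N$ solve \eqref{scheme} with $X^N(0)=\xi^N$. This is an equilibrium solution for $\mu_N$. Define $J^{N,k}_t$ by \eqref{chaos} with $P^N,D^N,\xi^N$ in place of $P,D,\xi$. These operators, and their partial sums over $k$, are contractions from $\cL$ to $L^2(\P)$.

We claim that $J^{N,k}_tg\to J^k_tg$ in $L^2(\P)$ for all $g\in L^2(\mu)$ and $t>0$. For $k=0$ this is Lemma \ref{mosco}. The induction step follows from
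\begin{multline*}
\E|J^{N,k+1}_tg-J^{k+1}_tg|^2\le4\int_0^t\E|D^NP^N_sg-DP_sg|^2\dd s\\
+4\sum_i\int_0^t\E\bigl|(J^{N,k}_s-J^k_s)(D_iP_{t-s}g)\bigr|^2\dd s .
\end{multline*}
The first term tends to zero by Lemma \ref{mosco}, and the second by \eqref{energy} and dominated convergence.

Let $F$ be a $1$-Lipschitz function of finitely many coordinates. Since $F(\xi^N)\to F(\xi)$ in $\cL$, the $k$-th chaos component of $F(X^N(t))$ converges to $J^k_tF$. By \eqref{tail}, the components of order at least $m$ have total second moment at most $2t/m$, \emph{uniformly in $N$}. Consequently
\[
F(X^N(t))\to\sum_{k\ge0}J^k_tF\quad\text{in }L^2(\P).
\]
Apply this to the coordinates. By \eqref{incr} and Lemma \ref{unif}, $X^N$ converges in probability in $C([0,T];E)$ to a process $X$. This process is adapted to $\xi$ and $W$, and it has law $\mu$ at each time. The identity
\begin{equation}\label{sum}
g(X(t))=\sum_{k\ge0}J^k_tg
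\end{equation}
holds for $g\in\cS$. It extends to $g\in L^2(\mu)$ because the partial sums are contractions. Summing \eqref{chaos} over $k$ now gives \eqref{mildeq}, so $X$ is a strong equilibrium solution. By \eqref{contr}, $\sup_t|X^N(t)-Y^N(t)|\le|\pi_N\zeta|/N\to0$ in probability, which proves (ii).

If the law of $\xi$ is only absolutely continuous with respect to $\mu$, we use the same measurable function of $(\xi,W)$. Both \eqref{ito} and convergence in probability are preserved under an absolutely continuous change of the initial law.

\emph{Uniqueness.} Let $X$ be any solution with $X(0)=\xi$, and let $A\in\F_0$. If $u$ and $Lu$ are bounded, then the stochastic integral in \eqref{ito} is bounded on bounded time intervals, and so it is a martingale. If $g,Lg,L^2g$ are bounded, it follows that $(s,v)\mapsto\E[1_AP_vg(X(s))]$ is continuously differentiable and that its two partial derivatives are equal. Hence
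\[
\E[1_Ag(X(t))]=\E[1_AP_tg(\xi)].
\]
This extends to every bounded $g$, since $\lambda^2(\lambda-L)^{-2}g\to g$ boundedly and in $\mu$-measure as $\lambda\to\infty$.

Let $p$ be the density of the law of $\xi$, and take $A=\{p(\xi)\le n\}$. Under $\P(\cdot|A)$ the law of each $X(t)$ is then at most $n\mu/\P(A)$, so \eqref{rem} applies. The numbers $q^m_t(g)$ do not depend on the solution. They tend to zero as $m\to\infty$, by \eqref{sum} for the equilibrium solution constructed above. Therefore \eqref{sum} holds on $A$ for our arbitrary solution as well, and its right side involves only $\xi$ and $W$. Letting $n\to\infty$ proves (i). The same argument works on a bounded time interval.

\emph{Identification of the drift.} Let $(g,\theta)\in\G$ with $g$ bounded. Composing with a smooth cut-off, we can approximate $(g,\theta)$ by pairs $(u,\nabla u)$ with uniformly bounded $u\in\cS$. Thus
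\[
\int\theta_i\dd\mu=-\int gB_i\dd\mu .
\]
We have $(x_i,e_i)\in\G$, and the case $g=0$ shows that $Dx_i=e_i$. For bounded $g$ and $s>0$ we obtain
\[
\int g\,LP_sx_i\dd\mu=-\int D_iP_sg\dd\mu=\int g\,P_sB_i\dd\mu .
\]
So $LP_sx_i=P_sB_i\to B_i$ in $L^1(\mu)$ as $s\to0$, while $P_sx_i\to x_i$ and $DP_sx_i\to e_i$ in $L^2$. Passing to the limit in \eqref{ito} with $u=P_sx_i$ gives (iii) in equilibrium. The general case follows by absolute continuity.
\end{proof}

By Fatou's lemma, every equilibrium solution inherits the bound \eqref{incr}.

\section{Proof of Theorem \ref{stab}}

Write $\xi=X(0)$ and $\eta=Y(0)$. Construct $X^N$ as in the previous section for both measures, using the same $\zeta$. Then $|\xi^N-\eta^N|\le|\xi-\eta|$. We may therefore assume that $\mu$ and $\nu$ are regular measures on $\R^N$ in the sense of the appendix. We may also assume that $F\in C_b^\infty$. Let $L,\widetilde L$ be the two generators. Fix any $\kappa\in(0,1]$ with
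\[
\E[1\wedge|\xi-\eta|^2]\le\kappa^9,
\]
and put $\rho=\sqrt{1-\kappa}$. It suffices to bound the left side of \eqref{stabineq} by $C(1+t)\kappa$.

Denote by $X^x(t;w)$ and $Y^y(t;w)$ the solutions with initial points $x,y$ and driving path $w$. With an independent copy $W'$ of $W$, define the random functions
\begin{align*}
u_t(x)&=\E\bigl[F\bigl(X^x(t;\rho W+\sqrt\kappa\,W')\bigr)\bigm|W\bigr],\\
v_t(y)&=\E\bigl[F\bigl(Y^y(t;\rho W+\sqrt\kappa\,W')\bigr)\bigm|W\bigr].
\end{align*}
They are independent of $(\xi,\eta)$, bounded by $1$, and $1$-Lipschitz by \eqref{contr}. Their spatial derivatives of each order have deterministic bounds on bounded time intervals. This justifies the differentiations below.

By Mehler's formula, $u_t(x)$ is obtained from $F(X^x(t;W))$ by multiplying the $k$-th chaos component by $\rho^k$. Since $(1-\rho^k)^2\le k\kappa$, estimate \eqref{tail} gives
\begin{equation}\label{decor}
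\E|F(X(t))-u_t(\xi)|^2\le2\kappa t,\qquad\E|F(Y(t))-v_t(\eta)|^2\le2\kappa t .
\end{equation}

The function $h_t(x,y)=\E[u_t(x)v_t(y)]$ is the expectation of $F(X^x(t))F(Y^y(t))$ when the two driving Brownian motions have correlation $\rho^2$. It therefore solves the Kolmogorov equation
\begin{equation}\label{kolm}
\partial_th_t=\bigl(L_x+\widetilde L_y+2\rho^2\nabla_x\cdot\nabla_y\bigr)h_t .
\end{equation}
The corresponding equations hold for the pairs $(u,u)$ and $(v,v)$. Apply $\nabla_x\cdot\nabla_y$ to the equation for $(u,u)$, put $y=x$ and integrate against $\mu$. Using \eqref{bochner}, we get
\[
\frac{\mathrm d}{\mathrm dt}\E\|\nabla u_t\|_\mu^2=-2\E\|Lu_t\|_\mu^2+2\rho^2\E\|\nabla^2u_t\|_\mu^2\le-2\kappa\,\E\|Lu_t\|_\mu^2 .
\]
The same holds for $v$. Since $|\nabla F|\le1$,
\begin{equation}\label{reg}
\int_0^\infty\E\bigl(\|Lu_s\|_\mu^2+\|\widetilde Lv_s\|_\nu^2\bigr)\dd s\le\frac1\kappa .
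\end{equation}

Next, the three versions of \eqref{kolm} give
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\E|u_t(\xi)-v_t(\eta)|^2={}&-2\kappa\,\E|\nabla u_t(\xi)-\nabla v_t(\eta)|^2\\
&-2\E\bigl[Lu_t(\xi)\,v_t(\eta)+\langle\nabla u_t(\xi),\nabla v_t(\eta)\rangle\bigr]\\
&-2\E\bigl[u_t(\xi)\,\widetilde Lv_t(\eta)+\langle\nabla u_t(\xi),\nabla v_t(\eta)\rangle\bigr].
\end{align*}
We drop the first term and apply Lemma \ref{ibp}, conditionally on $W$, to the other two. The derivative is then at most
\[
C\kappa+C\kappa^2\,\E\bigl(\|Lu_t\|_\mu^2+\|\widetilde Lv_t\|_\nu^2\bigr).
\]
At time zero, $\E|F(\xi)-F(\eta)|^2\le4\kappa^9$. Integrating and using \eqref{reg}, we find $\E|u_t(\xi)-v_t(\eta)|^2\le C(1+t)\kappa$. Together with \eqref{decor}, this proves the theorem. \qed

\section{Proof of Theorems \ref{flow} and \ref{memory}}

\begin{proof}[Proof of Theorem \ref{flow}]
Let $\Psi^N(x,b)$ solve \eqref{scheme} with initial value $\pi_Nx$ and additional drift $\pi_Nb$. These maps satisfy \eqref{mono}, and by \eqref{contr}
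\begin{equation}\label{lip}
\sup_{t\le T}|\Psi^N(x,b)(t)-\Psi^N(y,c)(t)|\le|x-y|+\int_0^T|b-c|\dd t .
\end{equation}
Let $\xi$ have law $\mu$. Since $\xi^N\to\xi$ in $H$ in probability, the $\mu_N$ are tight in $H$. Lemma \ref{unif} shows that $X^N$, and hence $\Psi^N(\xi,0)$, converges in probability in $C([0,T];H)$.

For $x\in S$ and $\delta>0$, the event $\{|\xi-x|<\delta\}$ has positive probability and is independent of $W$. Conditioning on it and using \eqref{lip}, we see that $\Psi^N(x,0)$ is Cauchy in probability. By the Cameron--Martin theorem, so is $\Psi^N(x,b)$ for deterministic $b\in L^2_{\rm loc}$.

Choose a subsequence that converges almost surely for a countable dense set of pairs $(x,b)$. By \eqref{lip} it converges, on the same event, for all pairs. Call the limit $\Phi$. It satisfies (i) and \eqref{lip}. By Theorem \ref{main}(ii), $\Phi(\xi,0)$ is the solution starting from $\xi$ whenever the law of $\xi$ is absolutely continuous. In particular $\Phi(x,0)$ stays in $S$ for $\mu$-almost every $x$. Continuity and the Cameron--Martin theorem extend this to all $\Phi(x,b)$.

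We turn to (ii). The second bound in \eqref{be} passes to the limit for bounded continuous functions on $H$. So for $s>0$ the law of $\Phi(x,0)(s)$ depends continuously on $x\in S$ in total variation. A fixed $\mu$-null set has probability zero under this law for $\mu$-almost every $x$, and hence for every $x\in S$. The law is thus absolutely continuous.

The flow property of $\Psi^N$ also passes to the limit, by \eqref{lip}. After time $s$, the process $\Phi(x,0)$ is therefore the solution of Theorem \ref{main} started at time $s$. So it is a solution on $(0,\infty)$. If $X$ is another one with the same limit at zero, then Theorem \ref{main}(i) and \eqref{lip}, used from time $s$, give
\[
|X(t)-\Phi(x,0)(t)|\le|X(s)-\Phi(x,0)(s)|\to0\qquad(s\downarrow0).
\]
If $b$ is bounded and predictable, then $\widetilde W=W+2^{-1/2}\int_0^\cdot b\dd t$ is a sequence of independent Brownian motions on $[0,T]$ under an equivalent measure. Since $\Psi^N(x,b)$ is the solution of \eqref{scheme} driven by $\widetilde W$, the claim reduces to the case $b=0$.

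For (iii), choose initial values $\xi^n\to\xi$ almost surely in $H$, with laws $\mu^n$ and $\mu$. Theorem \ref{stab} with $F=\tanh x_i$ shows that the coordinates of the equilibrium solutions converge in probability at each time. By Lemma \ref{unif}, the solutions converge in probability in $C([0,T];H)$. Conditioning on $\{|\xi-x|<\delta\}$ as above proves (iii) for $b=0$. The Cameron--Martin theorem and \eqref{lip} give the general case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{memory}]
We argue for fixed $\omega$. By \eqref{mono}, the restriction of $\Phi(x,b)$ to $[0,t]$ depends only on that of $b$. Suppose that the solution exists and is unique up to a deterministic time $t_0$. We extend it to $I=[t_0,t_0+r_0]$. For $t\in I$, the segments of any two continuations agree on $[-r,-r_0]$. Uniqueness thus follows from \eqref{mono}, \eqref{M} and Gronwall's lemma.

For existence we use the scheme of \cite{RS10}, with steps chosen by the path. Put $b^n=f(X_\cdot)$ on $[0,t_0)$ and $\tau_0=t_0$. Define $b^n$ and $X^n=\Phi(\varphi(0),b^n)$ recursively, with $X^n_0=\varphi$. For $t\in[\tau_k,\tau_{k+1})$ let
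\[
\overline X{}^n_t(u)=X^n((t+u)\wedge\tau_k),
\]
and let $b^n(t)$ be the projection of $f(\overline X{}^n_t)$ onto the ball of radius $n$ about the origin. Here $\tau_{k+1}$ is the first time after $\tau_k$ at which $|X^n(t)-X^n(\tau_k)|=1/n$. The $\tau_k$ cannot accumulate, since $b^n$ is bounded and $\Phi$ produces continuous paths. By construction, $\|\overline X{}^n_t-X^n_t\|\le1/n$.

Let $Z$ be the continuation with zero forcing on $I$. As long as $|X^n-Z|\le R$, we have $|f(\overline X{}^n_t)|\le M_R$ for a constant $M_R$. For $n\ge M_R$ the projection is then inactive, and \eqref{M} gives
\[
\langle b^n(t),X^n(t)-Z(t)\rangle\le K(\|X^n_t-Z_t\|+1)^2+|f(Z_t)|(\|X^n_t-Z_t\|+1)+1 .
\]
By \eqref{mono} and Gronwall's lemma, this yields a bound on $|X^n-Z|$ that does not depend on $R$. Choose $R$ larger than that bound. For $n,m\ge M_R$ and $\delta=1/n+1/m$, we then have throughout $I$
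\[
\langle b^n(t)-b^m(t),X^n(t)-X^m(t)\rangle\le K(\|X^n_t-X^m_t\|+\delta)^2+2M_R\delta .
\]
By \eqref{mono} and Gronwall's lemma again, $X^n$ converges uniformly on $I$ to some $X$. Then $b^n\to f(X_\cdot)$ boundedly, and \eqref{lip} shows that $X$ is a solution. Every $X^n$ is adapted to $\varphi$ and $W$, and hence so is $X$.
\end{proof}

\section{Proof of Theorems \ref{sinh} and \ref{dyson}}

\begin{proof}[Proof of Theorem \ref{sinh}]
Let $\lambda_i\ge1$ be the eigenvalues of $1-\Delta$. The function
\[
U_\eps=\int_{\T^2}(a_+M^\eps_++a_-M^\eps_-)\dd x
\]
is nonnegative and convex, so $\mu^\eps\propto\ee^{-U_\eps}\gamma$ is log-concave. By bounded convergence, $\mu^\eps\to\mu$ in total variation. Hence $\mu$ is log-concave. All these measures are equivalent to $\gamma$, and they live on $H^{-\delta}$.

For $u\in\cS$, Gaussian integration by parts gives
\[
\int\partial_iu\,\ee^{-U_\eps}\dd\gamma=\int u\,(\lambda_i\phi_i+\partial_iU_\eps)\,\ee^{-U_\eps}\dd\gamma,
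\]
where $\partial_iU_\eps=\alpha\langle a_+M_+^\eps-a_-M_-^\eps,\varrho_\eps*e_i\rangle$. Since $|\partial_iU_\eps|\le\alpha\|e_i\|_\infty U_\eps$ and $U_\eps\ee^{-U_\eps}\le1$, we may let $\eps\to0$ in this identity. By Theorem \ref{main}(iii), the solutions for $\mu^\eps$ and $\mu$ satisfy the two equations in the statement. By Lemma \ref{unif} with $w_i=\lambda_i^{-\delta}$, their paths are continuous in $H^{-\delta}$. The nonlinearity in \eqref{sinheq} is Lipschitz on bounded subsets of $H^{-\delta}$, so \eqref{sinheq} has no other solution with such paths.

By absolute continuity we may assume that $\xi$ has law $\mu$. Along any sequence $\eps\to0$, choose initial values $\xi^\eps$ with laws $\mu^\eps$ such that $\P(\xi^\eps\ne\xi)\to0$. By Theorem \ref{stab} and Lemma \ref{unif}, the corresponding equilibrium solutions converge in probability in $C([0,T];H^{-\delta})$ to the solution for $\mu$. On $\{\xi^\eps=\xi\}$ they agree with the solutions of \eqref{sinheq}.
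\end{proof}

\begin{proof}[Proof of Theorem \ref{dyson}]
The functions $\sin t$ and $t^{-1}\sin t$ are log-concave on $(0,\pi)$. Hence $\mu^n$ and $\mu$ are log-concave. By Pr\'ekopa's theorem, each gap has a density $y^\beta q(y)$ under $\mu^n$, with $q$ log-concave. Compare it with the Gamma density proportional to $y^\beta\ee^{-(\beta+1)y}$. Both have mean one, and the set on which the first is larger is an interval. Thus the gap is dominated by the Gamma variable in the convex order. In particular, $\int y_i^p\dd\mu^n$ is bounded uniformly in $i$ and $n$ for each $p>-1-\beta$.

Let $b_i$ be the drift in \eqref{dysoneq}. Integration by parts and the partial fraction expansion of the cotangent give
\begin{equation}\label{dysonibp}
\int(\partial_{x_{i+1}}-\partial_{x_i})u\dd\mu^n=-\int u\,b_i\dd\mu^n
\end{equation}
for every $C_b^\infty$ function $u$ of finitely many gaps, once $n$ is large. There is no boundary term, since the density vanishes at collisions.

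Each term of the series in $b_i$ has the form $y_i/(d(d+y_i))$, where $d$ is a sum of $k$ gaps, and each $k\ge1$ occurs twice. Choose $\theta\in(0,1)$ and $p,p'>1$ with $p'(1+\theta)<p<1+\beta$. The term is at most $y_i^\theta d^{-1-\theta}$. Jensen's inequality gives $\|d^{-1}\|_{L^p(\mu^n)}\le C/k$. By H\"older's inequality, the term has norm at most $Ck^{-1-\theta}$ in $L^{p'}(\mu^n)$. These bounds are uniform in $n$ and pass to $\mu$. All terms are continuous where the gaps are positive. Hence $b_i\in L^1(\mu)$, and \eqref{dysonibp} holds for $\mu$.

Finally, apply the Gram--Schmidt procedure to the vectors $e_{i+1}-e_i$, whose span is dense in $\ell^2(\Z)$. This gives an orthonormal basis $(h^k)$ with the same algebraic span. The coordinates $\langle h^k,x\rangle$ identify the space of gaps linearly and homeomorphically with $E$. The processes $\langle h^k,W\rangle$ are independent Brownian motions, and the $k$-th partial derivative is the derivative in the direction $h^k$. Theorem \ref{main}(i) and (iii) now apply. Finite linear combinations of the resulting equations give \eqref{dysoneq}.
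\end{proof}

\section{Appendix}

Call a probability measure $\mu=\ee^{-V}\dd x$ on $\R^N$ \emph{regular} if $V$ is smooth and convex and each of its derivatives of order at least two is bounded. For such a measure we recall some standard facts from \cite{BGL14}. The operator $L$ is the closure of $\Delta-\nabla V\cdot\nabla$ on $C_c^\infty$, and $P_t$ is the semigroup of the reversible diffusion $\dd X=-\nabla V(X)\dd t+\sqrt2\dd W$. In equilibrium this diffusion satisfies \eqref{ito}. One has the gradient bounds
\begin{equation}\label{be}
|\nabla P_sg|\le P_s|\nabla g|,\qquad|\nabla P_sg|\le\frac{\|g\|_\infty}{\sqrt{2s}},
\end{equation}
and Bochner's inequality for the Hilbert--Schmidt norm of the Hessian,
\begin{equation}\label{bochner}
\|\nabla^2u\|_\mu\le\|Lu\|_\mu,\qquad u\in C_b^\infty .
\end{equation}
If two solutions $X,X'$ have the same noise and additional drifts $b,c$, then monotonicity of $\nabla V$ gives \eqref{mono} for their difference, as well as
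\begin{equation}\label{contr}
|X(t)-X'(t)|\le|X(0)-X'(0)|+\int_0^t|b-c|\dd s .
\end{equation}

\begin{lemma}\label{smooth}
The convolution of a log-concave probability measure $\mu$ on $\R^N$ with a centred Gaussian law of covariance $a\,\mathrm{Id}$, $a>0$, is regular.
\end{lemma}

\begin{proof}
Up to a constant, its potential is $V(y)=|y|^2/(2a)-\Lambda(y/a)$, where $\Lambda(\theta)=\log\int\ee^{\langle\theta,x\rangle-|x|^2/(2a)}\mu(\mathrm dx)$. This potential is convex because convolution preserves log-concavity. The derivatives of $\Lambda$ are the cumulants of a log-concave measure, whose covariance is at most $a\,\mathrm{Id}$ by the convexity of $V$. The central moments of a log-concave measure are bounded in terms of its covariance \cite{Bo74}.
\end{proof}

In the next two lemmas, $C$ is a universal constant. In particular it does not depend on $N$.

\begin{lemma}\label{noise}
Let $\mu$ be regular and let $F$ be $1$-Lipschitz. For every initial point, the chaos components $I_k$ of $F(X(t))$ satisfy
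\begin{equation}\label{tail}
\sum_{k\ge1}k\,\E|I_k|^2\le2t .
\end{equation}
In equilibrium,
\begin{equation}\label{incr}
\E|F(X(t))-F(X(s))|^4\le C|t-s|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may assume that $F\in C_b^\infty$. By \eqref{contr}, shifting $W$ by $\int_0^\cdot h\dd s$ changes $F(X(t))$ by at most $\sqrt{2t}\,\|h\|_{L^2}$. The Malliavin derivative therefore has norm at most $\sqrt{2t}$. Its mean square is the left side of \eqref{tail}; see \cite[Section 1.2]{Nu06}.

For \eqref{incr}, apply It\^o's formula to $X$ and to its time reversal and subtract, as in \cite{LZ88}. The terms containing $LF$ cancel. The increment is thus half the difference of a forward and a backward martingale increment, each with quadratic variation at most $2|t-s|$. Now use the Burkholder--Davis--Gundy inequality.
\end{proof}

The following lemma is the main step towards Theorem \ref{stab}. For $\xi=\eta$ its left side vanishes. Note that it assumes no pointwise bound on second derivatives.

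\begin{lemma}\label{ibp}
Let $\xi,\eta$ have regular laws $\mu,\nu$ on $\R^N$, with generators $L,\widetilde L$. Suppose that $\E[1\wedge|\xi-\eta|^2]\le\kappa^9$, where $0<\kappa\le1$. If $u,v\in C_b^\infty$ are $1$-Lipschitz and bounded by $1$, then
\[
\bigl|\E\bigl[Lu(\xi)\,v(\eta)+\langle\nabla u(\xi),\nabla v(\eta)\rangle\bigr]\bigr|\le C\kappa+C\kappa^2\bigl(\|Lu\|_\mu^2+\|\widetilde Lv\|_\nu^2\bigr).
\]
\end{lemma}

\begin{proof}
Put $a=\|Lu\|_\mu$, $b=\|\widetilde Lv\|_\nu$, $s=\kappa^3$ and $\tau=\kappa^{7/2}$. Let $g=\widetilde P_sv$, where $\widetilde P$ is the semigroup of $\nu$. Then $g$ is $1$-Lipschitz and bounded by $1$. Define
\[
w(x)=\sup_z\inf_y\Bigl(g(y)+\frac{|z-y|^2}{4\tau}-\frac{|z-x|^2}{2\tau}\Bigr).
\]
By \cite{LL86}, $w$ is differentiable and $\nabla w$ is $\tau^{-1}$-Lipschitz. Directly from the definition, $w$ is $1$-Lipschitz, $|w|\le1$ and $g-\tau\le w\le g$. Hence
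\begin{equation}\label{wv}
\|w-v\|_\nu\le\tau+sb .
\end{equation}

The infimum may be restricted to $|y-z|\le4\tau$, and the supremum to $|z-x|\le2\tau$. Thus $w$ is a supremum of infima of functions $g(\cdot+p)+\text{const}$ with $|p|\le6\tau$. Using both bounds in \eqref{be}, we get
\[
|\nabla w(x)|\le\sup_{|p|\le6\tau}|\nabla g(x+p)|\le\sup_{|p|\le6\tau}\widetilde P_s|\nabla v|(x+p)\le\widetilde P_s|\nabla v|(x)+\frac{6\tau}{\sqrt{2s}} .
\]
Since $\tau/\sqrt s=\kappa^2$, it follows that $\|\nabla w\|_\nu^2\le\|\nabla v\|_\nu^2+C\kappa^2$. Integration by parts and \eqref{wv} now give
\begin{equation}\label{dwv}
\|\nabla w-\nabla v\|_\nu^2=\|\nabla w\|_\nu^2-\|\nabla v\|_\nu^2+2\int(w-v)\widetilde Lv\dd\nu\le C(\kappa^2+\kappa^3b^2).
\end{equation}

The pointwise bounds on $w$ allow us to pass from $\eta$ to $\xi$. In $L^2(\P)$,
\[
\|w(\xi)-w(\eta)\|\le2\kappa^{9/2},\qquad\|\nabla w(\xi)-\nabla w(\eta)\|\le2\kappa^{9/2}/\tau=2\kappa .
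\]
Finally, $\E[Lu(\xi)w(\xi)+\langle\nabla u(\xi),\nabla w(\xi)\rangle]=0$. By \eqref{wv} and \eqref{dwv}, the quantity to be estimated is therefore at most
\[
a\|w(\xi)-v(\eta)\|+\|\nabla w(\xi)-\nabla v(\eta)\|\le a(3\kappa^{7/2}+\kappa^3b)+C(\kappa+\kappa^{3/2}b).
\]
Young's inequality completes the proof.
\end{proof}

For weights $0<w_i\le1$, let $H_w$ be the Hilbert space with norm $|x|_w^2=\sum_iw_ix_i^2$.

\begin{lemma}\label{unif}
Let $X^n$ be continuous $E$-valued processes such that $X^n(t)$ has a law $\mu^n$ not depending on $t$. Suppose that they satisfy \eqref{incr} for all $1$-Lipschitz functions of finitely many coordinates, and that $X^n_i(t)$ converges in probability for all $i$ and $t$. Then $X^n$ converges in probability in $C([0,T];E)$. If $(\mu^n)$ is tight in $H_w$, then the paths are continuous in $H_w$, and $X^n$ converges in probability in $C([0,T];H_w)$.
\end{lemma}

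\begin{proof}
By Kolmogorov's criterion, the expected modulus of continuity of $F(X^n)$ on $[0,T]$ at scale $\delta$ is at most $C_T\delta^{1/5}$, uniformly in $n$ and $F$. This gives the first claim. Now take $F(x)=|\pi_Mx-\pi_mx|_w$ and let $M\to\infty$. We obtain
\[
\E\Bigl[1\wedge\sup_{t\le T}|X^n(t)-\pi_mX^n(t)|_w\Bigr]\le C_T\delta^{1/5}+\Bigl(1+\frac T\delta\Bigr)\int1\wedge|x-\pi_mx|_w\,\mu^n(\mathrm dx).
\]
By tightness, the integral tends to zero as $m\to\infty$, uniformly in $n$. Since $\delta$ is arbitrary, the remaining claims follow.
\end{proof}

\end{document}
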